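\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}

\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lcs}{LCS}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\E}{\mathbb{E}}

\title{Fully Polynomial Approximation for Longest Common Subsequence over Many Strings}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Design and analysis of algorithms}
\keywords{approximation schemes, longest common subsequence, multiple alignment, branching programs}
\nolinenumbers

\begin{document}
\maketitle

\begin{abstract}
Dynamic programming finds a longest common subsequence (LCS) of $m$ strings of length $n$ in $O(n^m)$ time, and under the Strong Exponential Time Hypothesis no exact algorithm has a smaller exponent. Faster approximation schemes have recently been found for two strings. Their guarantees are stated for fixed accuracy and do not cover three or more strings.

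We show that the exponent drops as soon as a \emph{polynomially small} error is allowed. For every $m\ge2$ there is a constant $c>0$ such that a $1-n^{-c}$ approximation for the LCS of $m$ strings, over any alphabet, can be found in randomized $O(n^{m-c})$ time. The analogous result holds for sum-of-pairs multiple alignment and, with additive error $n^{1-c}$, for alignment under arbitrary bounded scores.

These results come from one theorem about dynamic programs. In any layered graph with $L$ layers, polynomial width and bounded weights, the weight of the heaviest path can be estimated to within $O(L^{1-\delta})$ from the weights in $O(L^{1-\delta})$ layers. In particular, every property decided by a polynomial-size oblivious read-once branching program has a tolerant tester making truly sublinearly many queries.
\end{abstract}

\section{Introduction}

The \emph{longest common subsequence} (LCS) of a collection of strings is the longest string that can be obtained from each of them by deleting letters. Together with edit distance and multiple sequence alignment, it is one of the basic ways to compare sequences. For $m$ strings of length $n$, all of these problems can be solved in $O(n^m)$ time. Under the Strong Exponential Time Hypothesis (SETH) this exponent is optimal for LCS \cite{ABW15} and for edit distance \cite{BI18}. It is therefore natural to ask how much accuracy must be given up to lower it.

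Until recently the known answers gave up a great deal, even for $m=2$. Over $k$ letters a $1/k$ approximation is trivial. Rubinstein and Song \cite{RS20} beat this ratio by a small constant for binary strings of equal length. Akmal and Vassilevska Williams \cite{AV21} did so for every fixed alphabet, and asked for unequal lengths and for better ratios. He and Li \cite{HL23} settled the first request. Over general alphabets, an $n^{-o(1)}$ approximation can be found in linear time \cite{Nos21}.

Two approximation schemes appeared in 2026. Mao and Rubinstein \cite{MR26} approximate LCS and edit distance within $1\pm\eps$ in $n^2/2^{\log^{\Omega(1)}n}$ time, which is not truly subquadratic. A preprint of OpenAI \cite{OAI26} approximates edit distance within $1+\eps$ in $n^{1+o(1)}$ time for every fixed $\eps$. It makes no claim of polynomial dependence on $1/\eps$, and its algorithm reverts to the quadratic dynamic program once $\eps$ is below order $1/\log\log n$. For more strings much less is known. If their LCS has length $\lambda n$, Das and Saha \cite{DS22} find a common subsequence of length about $\lambda^2n/2$ in $\tilde O(n^{\lfloor m/2\rfloor+1})$ time.

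\paragraph*{Our results.}
Our first result is that a polynomially small error already buys a polynomial speedup, for any fixed number of strings.

\begin{theorem}\label{thm:lcs}
For every $m\ge2$ there is a constant $c>0$ with the following property. Given $m$ strings of length at most $n$ over any alphabet, in $O(n^{m-c})$ time we can find
\begin{enumerate}
\item a common subsequence whose length is at least $1-n^{-c}$ times the optimum, and
\item an alignment whose sum-of-pairs cost is at most $1+n^{-c}$ times the optimum.
\end{enumerate}
\end{theorem}

Running the exact algorithm when $\eps<n^{-c}$, we get $1\pm\eps$ approximations in $O(n^{m-c}/\eps)$ time for all $\eps\in(0,1)$. For LCS, the factor $1/\eps$ cannot be replaced by $(1/\eps)^{o(1)}$ under randomized SETH, since $\eps<1/n$ forces an exact answer. Removing the randomness would imply new circuit lower bounds, already for $m=2$ \cite{CGLRR19}. Our constant $c$ is extremely small, and for the edit distance of two strings at fixed accuracy the algorithm of \cite{OAI26} is much faster than ours.

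The proof uses neither the triangle inequality nor the planarity of the alignment grid. It rests on our second result, which applies to every dynamic program with polynomially many states per stage and bounded rewards.

\begin{theorem}\label{thm:layers}
For every $C\ge1$ there is a constant $\delta>0$ with the following property. Suppose we know the edges of a layered graph with $L$ layers and width at most $L^C$, but not the edge weights, which lie in $[0,1]$. By reading the weights in $O(L^{1-\delta})$ nonadaptively chosen layers, in $L^{O(1)}$ time we can estimate the weight of the heaviest path between every two connected vertices to within $O(L^{1-\delta})$.
\end{theorem}

Newman \cite{New02} proved that properties decided by oblivious read-once branching programs of constant width can be tested with a constant number of queries. Bollig \cite{Bol05} showed that this fails already for programs of almost linear size. \Cref{thm:layers} shows that a sublinear bound survives at every polynomial size.

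\begin{corollary}\label{cor:test}
For every $C\ge1$ there is a constant $\delta>0$ with the following property. Given a possibly nondeterministic oblivious read-once branching program of width at most $n^C$ that accepts some string, we can estimate the Hamming distance from $x\in\{0,1\}^n$ to the accepted set to within $O(n^{1-\delta})$ using $O(n^{1-\delta})$ nonadaptive queries to $x$.
\end{corollary}

\Cref{sec:reduction} derives \Cref{thm:lcs} and \Cref{cor:test} from \Cref{thm:layers} and explains which ideas we take from earlier work. \Cref{sec:extend} proves \Cref{thm:layers} from a lemma about constant accuracy, and \Cref{sec:block} proves that lemma.

\paragraph*{Preliminaries.}
Our algorithms are randomized, run on a word RAM, and succeed with probability at least $2/3$. We treat $m$ as a constant, and $\log$ has base two.

An \emph{alignment} partitions the letters of the strings into a sequence of \emph{columns}. Each column has at most one letter from each string, and the letters of each string appear in order. The \emph{sum-of-pairs cost} of a column is the number of pairs of strings that differ in it, where a letter differs from the absence of a letter. For $m=2$ the least total cost is the edit distance.

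A \emph{layered graph} has vertex sets numbered $0,\dots,L$, which we call \emph{slices}. Its $i$th \emph{layer} consists of edges directed from slice $i-1$ to slice $i$. Its \emph{width} is the largest size of a slice. We write $D(u,v)$ for the largest weight of a path from $u$ to $v$, or $-\infty$ if there is none. A \emph{segment} is a pair $e=(u,v)$ with $D(e)$ finite, and its length $|e|$ is the number of layers it spans. We can tell which pairs are segments without reading any weights.

\section{Reduction to Layered Graphs \& Obstacles to Sampling}
\label{sec:reduction}

We first obtain an additive guarantee for arbitrary scores.

\begin{theorem}\label{thm:additive}
For every $m\ge2$ there is a constant $c>0$ with the following property. Suppose we are given $m$ strings of length at most $n$, and every possible column has a score in $[0,1]$ that can be computed in constant time. Then in $O(n^{m-c})$ time we can find an alignment whose total score is within $O(n^{1-c})$ of the maximum $\OPT$.
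\end{theorem}

\begin{proof}
Pad the strings with blanks, which the score ignores, so that all have length $n$ and $n$ is a power of two. Take $\delta<1$ from \Cref{thm:layers} with $C=2m$, and choose $b\ge4$ so that its running time is $O(L^b)$. Choose powers of two $L=\Theta(n^{1/b})$ and $\eta=\Theta(L^{-\delta/(2m)})$, with $\eta\le1$. Put $s=\eta n/L$ and $\ell=mn/L$.

Slice $i$ consists of the vectors in $\{0,s,2s,\dots,n\}^m$ with coordinate sum $i\ell$. There are at most $(L/\eta+1)^{m-1}\le L^{2m}$ of them. Vectors $p\le q$ describe a \emph{box}, consisting of one substring of each string. If they lie in consecutive slices, we join them by an edge whose weight is $1/\ell$ times the best score of their box. This weight lies in $[0,1]$.

A path of weight $w$ from the first slice to the last gives an alignment of score $\ell w$. Conversely, list the letters of an optimal alignment column by column. Cut each string into chunks of $s$ letters. Let moment $i$ be the first time at which $i\ell/s$ chunks have been completely listed. These chunks determine a vector $p_i$ in slice $i$, and at most $ms$ further letters have been listed by then. Discard every column that contains such a further letter or is split by a moment. Each remaining column lies in a single box $(p_{i-1},p_i)$. We have discarded at most $L(ms+1)=O(\eta n)$ columns, and their letters can be given columns of their own. So the path $p_0,\dots,p_L$ has weight at least $(\OPT-O(\eta n))/\ell$.

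To read a layer, we run the usual dynamic program from each of its starting vectors. This takes $O((L/\eta)^{m-1}\ell^m)$ time, so all the layers requested by \Cref{thm:layers} take $O(n^mL^{-\delta/2})$ time.

Finally, choose a power of two $h=\Theta(L^{1-\delta/2})$. In $L^{O(1)}$ time, which is $O(n)$ if $b$ is large enough, select one vertex in every $h$th slice so as to maximize the sum of the estimates between consecutive selections. The best path through these vertices is within $(L/h)\cdot O(L^{1-\delta})=O(L^{1-\delta/2})$ of the heaviest path. Solve the $L/h$ resulting boxes exactly, in $O((L/h)(h\ell)^m)=O(n^mL^{-\delta/2})$ time. The total loss is $O(\eta n+nL^{-\delta/2})$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:lcs}]
For LCS, a column scores $1$ if it consists of $m$ equal letters and $0$ otherwise. For sum-of-pairs, a column with $a$ letters and cost $y$ scores $(a-y/\binom m2)/m$. Since the total number of letters is fixed, \Cref{thm:additive} solves both problems with additive error $O(n^{1-c})$. This is a relative error of $O(n^{-c/2})$ unless the optimum is below $d=n^{1-c/2}$.

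An optimum below $d$ can be found exactly in $\tilde O(dn^{m-1})$ time by standard methods. For LCS, consider each $j\le d$ and each choice of prefixes of the first $m-1$ strings. Tabulate the shortest prefix of the last string that shares a subsequence of length $j$ with them, using one search for the next occurrence of a letter per entry. For sum-of-pairs, restrict the dynamic program to the $O(nd^{m-1})$ tuples of prefixes whose lengths differ by at most $d$. We return the better of the two solutions found, and decrease $c$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:test}]
Join two states of the program if there is a transition between them. Give this edge weight $1$ if some such transition agrees with the bit of $x$ being read, and weight $0$ otherwise. The heaviest path from the start state to an accepting state has weight $n$ minus the distance, and reading a layer takes one query.
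\end{proof}

It is tempting to prove \Cref{thm:layers} by finding the best path on a random set of layers and rescaling. As Mao and Rubinstein \cite{MR26} discuss, this fails because a path can be good exactly on the sampled layers. Both \cite{MR26} and \cite{OAI26} deal with this by showing that an optimal alignment is nearly straight at a typical scale. There are only $O(\log n)$ scales to average over, so such an argument does not by itself give polynomial accuracy. Moreover, straightness has no meaning in a general layered graph.

We rely instead on the fact that a slice has only polynomially many vertices, so that there cannot be many essentially different routes at every scale. In \Cref{sec:block} we use this to get constant accuracy from a small fraction of the layers, even when arbitrary known numbers are added to the weights. In \Cref{sec:extend} these known numbers are coarse estimates, and only the corrections to them are sampled. Each halving of the error then costs a constant factor.

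Several ingredients have precedents. Rounding alignments to coarse grids is standard (see e.g.\ \cite{CDGKS20}). Assigning random precisions along a tree of intervals goes back to Andoni, Krauthgamer and Onak \cite{AKO10}, and sampling corrections to coarse estimates is the idea of multilevel Monte Carlo \cite{Gil08}. The algorithm of \cite{OAI26} also predicts a route from earlier estimates by an entropy-regularized rule and requests current estimates from only some children. Our count of failed predictions is a weighted majority argument \cite{LW94}.

\section{Extending to Polynomial Accuracy}
\label{sec:extend}

This section proves \Cref{thm:layers}. We need the following lemma, whose proof is postponed to \Cref{sec:block}.

\begin{lemma}[Constant Accuracy]\label{lem:block}
Fix $C',\gamma>0$. For infinitely many powers of two $B$ there is a random set $S\subseteq\{1,\dots,B\}$, containing each element with probability at most $q=\exp(-(\log B)^{1/25})$, with the following property. Consider any layered graph with $B$ layers and width at most $B^{C'}$, in which each weight is a \emph{public} real number plus a \emph{hidden} number in $[0,1]$. Let $e$ be a segment of length $B$. From the public numbers, the randomness that generated $S$, and the hidden numbers in the layers of $S$, we can compute an integer that is within $\gamma B$ of $D(e)$ with probability at least $0.99$.
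\end{lemma}

We may assume that $C$ is an integer and, after appending dummy layers, that $L$ is a power of two. Apply \Cref{lem:block} with $C'=410(C+2)$ and $\gamma=2^{-17}$. Fix a sufficiently large constant $B$ that it provides, and put
\[ g=1/\log B,\qquad r=2(C+2)\log B. \]
The accuracy that we promise for a segment depends on how many vertices lie on its nearly optimal paths.

\begin{definition}[Thickness and Easy Queries]
For a segment $e=(u,v)$ and a vertex $z$, let $\slack_e(z)=D(e)-D(u,z)-D(z,v)\in[0,\infty]$. Let $n_e(s)$ be the number of vertices with slack at most $s$. The \emph{thickness} of $e$ at precision $\Delta>0$ is
\[ \phi(e,\Delta)=\sup_{\lambda\ge1}\ \lambda^{-1/2}\,n_e(\lambda\Delta)^{1/r}. \]
The query $(e,\Delta)$ is \emph{$Q$-easy} if $\Delta\ge Q|e|^{1-g}\phi(e,\Delta)$.
\end{definition}

A \emph{chain} for $e=(u,v)$ is a sequence of vertices from $u$ to $v$ in which consecutive vertices form segments, called its \emph{links}. Its \emph{loss} is $D(e)$ minus the sum of $D(f)$ over its links $f$.

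\begin{lemma}[Properties of Thickness]\label{lem:thick}
\begin{enumerate}
\item Thickness is at least $1$ and nondecreasing in $\Delta$. If $(e,\Delta)$ is $Q$-easy and $\lambda\ge1$, then $(e,\lambda^2\Delta)$ is $\lambda Q$-easy.
\item If $f$ is a link of a chain for $e$ with loss $s$, then $\slack_e(z)\le s+\slack_f(z)$ for all $z$. Hence $\phi(f,\Delta)\le\phi(e,\Delta)$ if $s=0$, and $\phi(f,\Delta)\le2\phi(e,\Delta)$ if $s\le2\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $n_e$ is positive and nondecreasing, and $\phi(e,\lambda^2\Delta)\le\lambda\phi(e,\Delta)$ by definition. This gives the first part. For the second, route the link $f$ through $z$. If $s\le2\Delta$ we get $n_f(\lambda\Delta)\le n_e(3\lambda\Delta)$ for all $\lambda\ge1$, and $\sqrt3<2$.
\end{proof}

From now on $\ell$, $Q$ and $\Delta$ are powers of two, with $1\le\ell\le L$ and $Q\ge1$.

\begin{definition}[Schemes]
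An \emph{$(\ell,Q)$-scheme} chooses a random set of layers, its \emph{sample}, without looking at the weights. It answers a query $(e,\Delta)$ with $|e|\le\ell$ by a number $X$, reading only sampled layers spanned by $e$. The answer is \emph{correct} if $X\le D(e)$ and, in case the query is $Q$-easy, also $X\ge D(e)-\Delta$. Each fixed query must be answered correctly with probability at least $0.9$. The \emph{density} of the scheme is the largest probability with which any layer is sampled.
\end{definition}

The correct answers form an interval. So the median of $2h+1$ independent copies errs with probability at most $2^{2h+1}10^{-h-1}\le2^{-h}$. We call this \emph{amplifying} the scheme to error $2^{-h}$. Some cases need no work.

\begin{lemma}[Base Cases]\label{lem:base}
The answer $0$ is correct if $|e|=0$, if $\Delta<1$, if $\Delta\ge L$, or if $Q\ge\ell^g$.
\end{lemma}
\begin{proof}
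We have $0\le D(e)\le|e|$. A query with $|e|\ge1$ and $\Delta<1$ is not $Q$-easy. If $Q\ge\ell^g$, every $Q$-easy query has $\Delta\ge|e|$.
\end{proof}

\paragraph*{The construction.}
We build $(\ell,Q)$-schemes by induction on $\ell$ and, for fixed $\ell$, by downward induction on $Q$. In the cases of \Cref{lem:base} we answer $0$, so the sample is empty if $Q\ge\ell^g$. Otherwise, if $Q\le2^{13}$, we sample every layer and answer exactly. There remains the case $2^{13}<Q<\ell^g$, in which $\ell>B^{13}$.

All the schemes used below are independent of one another, and are shared by all queries. Queries with $|e|\le\ell/2$ are passed to an $(\ell/2,Q)$-scheme.

Divide the layers into \emph{blocks} of length $\ell_0=2\ell/B$. A \emph{frame} is a run of $B$ blocks starting at a multiple of $\ell$, possibly extending past the last layer. Each frame \emph{selects} some of its blocks using its own copy of the set $S$ from \Cref{lem:block}. Given a query $(e,\Delta)$ with $e=(u,v)$, $\ell/2<|e|\le\ell$ and $\Delta\ge1$, fix a frame containing $e$ and put
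\[ \Delta_0=\frac{\Delta}{8B},\qquad \ell_k=\frac{\ell_0}{128^k},\qquad
\Delta_{k,j}=\frac{\Delta_0}{32^k128^j},\qquad N_k=2^{r(k+1)}. \]
Let $K$ be the least index with $\ell_K<128$.

\emph{Step 1: hubs.} For each $0\le k<K$, we put every vertex $z$ of finite slack through tests $j=k+1,\dots,\log\ell$. Test $(k,j)$ has its own $(\ell,2^jQ)$-scheme, amplified to error $2^{-30rj}$. It queries $(u,z)$, $(z,v)$ and $e$ at precision $s_j=4^{j+1}\Delta$, and $z$ passes if the answers satisfy
\[ X(u,z)+X(z,v)\ge X(e)-2s_j. \]
Let $F_k$ be the set of vertices that pass all these tests. The set $H_k$ of \emph{hubs} consists of $N_k^{12}$ independent uniform draws from $F_k$, and is empty if $F_k$ is.

\emph{Step 2: edges.} Form a graph on $u$, $v$ and all the hubs. Every segment of positive length between these vertices gets an edge of weight zero. Next, for all $0\le j\le k<K$, every segment $f$ of positive length that lies inside a block and has both ends in $H_k$ gets the following edges.
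\begin{itemize}
\item A \emph{coarse} edge, weighted by the answer to $(f,4^{k+8}\Delta_{k,j})$. For each $k$, these answers come from one $(\ell,2^{k+1}Q)$-scheme amplified to error $N_k^{-30}$.
\item If $k\le16$, a \emph{fine} edge, weighted by the answer to $(f,\Delta_{k,j})$. These answers come from one $(\ell/2,Q/128)$-scheme amplified to error $N_{16}^{-30}$, the \emph{fine scheme}.
\end{itemize}
Let $G(z,z')$ be the weight of the heaviest path from $z$ to $z'$ that uses no fine edges. Define $G_i(z,z')$ in the same way, but allow the fine edges in the $i$th block of the frame.

\emph{Step 3: the answer.} Let $\rho=2^{17}\Delta_0$. Build an auxiliary graph with $B$ layers, whose slices are copies of $\{u,v\}\cup H_0\cup\dots\cup H_{16}$. Its width is at most $2^{205r}=B^{C'}$. Layer $i$ has an edge for every segment $(z,z')$, including $z=z'$. This edge has public weight $G(z,z')/\rho$ and hidden weight $\min\{1,(G_i(z,z')-G(z,z'))/\rho\}$.

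Let $\Theta$ be $\rho$ times the weight of the heaviest path from $u$ in the first slice to $v$ in the last. \Cref{lem:block} estimates $\Theta$ to within $\gamma B\rho=B\Delta_0$. We return this estimate minus $B\Delta_0$.

Fine edges are defined in every block but need to be evaluated only in selected blocks. Accordingly, our sample is the union of the samples of all the schemes used, except that the fine scheme contributes only its layers in blocks selected by some frame.

\paragraph*{The analysis.}
Fix a query as above and write $\phi=\phi(e,\Delta)$. We first show that the hubs meet large sets of nearly optimal vertices.

\begin{lemma}[Hubs]\label{lem:hubs}
Suppose $(e,\Delta)$ is $Q$-easy. Fix at most $N_k$ sets, each consisting of at least $\phi^rN_k^{-6}$ vertices $z$ with $\slack_e(z)\le\Delta$. Then $H_k$ meets all of them with probability at least $1-2/N_k$.
\end{lemma}
\begin{proof}
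If $\slack_e(z)\le\Delta$, then by \Cref{lem:thick} all three queries of test $(k,j)$ are $2^jQ$-easy, and $z$ passes when they are answered correctly. So $z\notin F_k$ with probability at most $\sum_{j>k}3\cdot2^{-30rj}\le6N_k^{-30}$. By Markov's inequality, $F_k$ contains at least half of each given set except with probability $12N_k^{-29}$.

If $\slack_e(z)>3s_j$, then correct answers make $z$ fail test $(k,j)$, because the query for $e$ is easy and the other two answers are not overestimates. At most $(2^{j+3}\phi)^r$ vertices have slack at most $3s_{j+1}\le4^{j+3}\Delta$, and every finite slack is at most $\ell$. Hence
\[ \E|F_k|\le(2^{k+3}\phi)^r+\sum_{j>k}(2^{j+3}\phi)^r\cdot3\cdot2^{-30rj}\le\phi^rN_k^4. \]
So $|F_k|\le\phi^rN_k^5$ except with probability $1/N_k$. When both events hold, each set makes up at least a fraction $N_k^{-11}/2$ of $F_k$, and is missed with probability at most $\exp(-N_k/2)$. A union bound finishes the proof.
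\end{proof}

The next lemma reroutes an optimal path through hubs. Where it cannot find a hub the path is thin, and thin segments can be estimated more accurately.

\begin{lemma}[Chain Through Hubs]\label{lem:chain}
Suppose $(e,\Delta)$ is $Q$-easy. With probability at least $0.99$, there is a chain for $e$ with loss at most $\frac{16}7B\Delta_0$ whose links lie inside blocks and have types $(k,j)$, $0\le j\le k\le K$, such that:
\begin{enumerate}
\item In each block and for each $k$, the \emph{budgets} $\Delta_{k,j}$ of the links with first index $k$ sum to at most $8^{-k}\Delta_0$.
\item A link $f$ with $k<K$ has both ends in $H_k$, and $(f,\Delta_{k,j})$ is $(Q/128)$-easy.
\item A link $f$ with $k=K$ has $D(f)\le\Delta_{K,j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\phi_{k,j}=\phi\cdot2^k128^{-j}$. We claim that
\begin{equation}\label{eq:budget}
\Delta_{k,j}\ge(Q/64)\,\ell_k^{1-g}\phi_{k,j}.
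\end{equation}
For $k=j=0$ this follows from $\Delta\ge Q\ell^{1-g}\phi/2$ and $\ell_0^{1-g}\le4\ell^{1-g}/B$. Increasing $j$ by one divides both sides by $128$. Increasing $k$ by one divides the left side by $32$, and the right side by at least $32$ because $128^g\le2$.

We build the chain in rounds $k=0,\dots,K-1$, dropping links of length zero. Before round $k$ some links are \emph{active}. Each active link $f$ has a type $(k,j)$ and satisfies
\begin{equation}\label{eq:active}
|f|\le\ell_k\qquad\text{and}\qquad\phi(f,\Delta_{k,j})\le\phi_{k,j}.
\end{equation}
To start, cut an optimal path for $e$ at the block boundaries and make all links active with type $(0,0)$.

In round $k$, treat each active link $f$ of type $(k,j)$ as follows. Cut an optimal path for $f$ into at most $128$ pieces of length at most $\ell_{k+1}$. Call a piece $f'$ \emph{thick} if $n_{f'}(\Delta_{k,j})^{1/r}>\phi_{k,j}/64$, and \emph{thin} otherwise.

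A thin piece satisfies \eqref{eq:active} with type $(k+1,j+1)$. Indeed, $\Delta_{k+1,j+1}=\Delta_{k,j}/4096$ and $\phi_{k+1,j+1}=\phi_{k,j}/64$. In the supremum defining its thickness, the terms with $\lambda\le4096$ are at most $\phi_{k,j}/64$ because the piece is thin. Since $n_{f'}\le n_f$, the other terms are at most $\lambda^{-1/2}(\lambda/4096)^{1/2}\phi_{k,j}=\phi_{k,j}/64$.

If there are at least two thick pieces, choose hubs $z,z'\in H_k$ that have slack at most $\Delta_{k,j}$ in the first and the last thick piece, respectively. Replace these two pieces and everything between them by three links: a \emph{connector} ending at $z$, the link $(z,z')$, and a connector starting at $z'$. This loses at most $2\Delta_{k,j}$. If there is just one thick piece, call that piece a connector.

By \Cref{lem:thick}, all new links have thickness at most $2\phi_{k,j}$ at precision $\Delta_{k,j}$. The link $(z,z')$ gets type $(k,j)$ and is final. It satisfies property 2 by \eqref{eq:budget}. The connectors become active with type $(k+1,j)$, and the surviving thin pieces become active with type $(k+1,j+1)$. Both kinds satisfy \eqref{eq:active}.

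The new active links have total budget at most $(2/32+128/4096)\Delta_{k,j}\le\Delta_{k,j}/8$. This gives property 1, and bounds the total loss by $2B\Delta_0\sum_k8^{-k}=\frac{16}7B\Delta_0$. A link that is still active at the end has $D(f)<128\le Q/64\le\Delta_{K,j}$, by \eqref{eq:budget} and because $\phi_{K,j}\ge\phi(f,\Delta_{K,j})\ge1$. This is property 3.

It remains to check that the hubs exist. Round $k$ needs $H_k$ to meet at most $2B\cdot128^k\le N_k$ sets. These are determined by the earlier rounds, and so are independent of $H_k$. Each has more than $(\phi_{k,j}/64)^r\ge\phi^rN_k^{-6}$ vertices. By \Cref{lem:thick}, these vertices have slack at most $\frac{16}7B\Delta_0+\Delta_0\le\Delta$ in $e$. \Cref{lem:hubs} bounds the total failure probability by $\sum_k2/N_k<0.01$.
\end{proof}

\begin{lemma}[Correctness]\label{lem:correct}
The construction is an $(\ell,Q)$-scheme.
\end{lemma}
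\begin{proof}
For each $k$, Step 2 makes at most $2N_k^{25}$ queries, and these are independent of the schemes that answer them. So with probability at least $0.99$ all its answers are correct. The selected blocks are independent of the auxiliary graph, so with probability at least $0.99$ our answer lies in $[\Theta-2B\Delta_0,\Theta]$. Assume both events.

No edge from Step 2 weighs more than the value of its segment. Hence $\Theta\le D(e)$, and we do not overestimate.

Now suppose the query is $Q$-easy and the chain of \Cref{lem:chain} exists. Call a link \emph{early} if $k\le16$ and \emph{late} if $16<k<K$. By property 2 and \Cref{lem:thick}, the coarse edge of an early or late link falls short of its value by at most $4^{k+8}\Delta_{k,j}$. The fine edge of an early link falls short by at most $\Delta_{k,j}$. By property 1, the coarse shortfalls in one block sum to at most $\sum_{k\ge0}2^{16-k}\Delta_0=\rho$, and those of its late links sum to at most $\Delta_0$.

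Credit an early link $f$ with $D(f)-\Delta_{k,j}$, a late link with the weight of its coarse edge, and any other link with zero. The total credit is at least
\[ D(e)-\left(\tfrac{16}7+\tfrac87+1\right)B\Delta_0\ge D(e)-5B\Delta_0. \]
For $0\le i<B$, let $y_i$ be the end of the last early link in the first $i$ blocks, or $u$ if there is none. Let $y_B=v$. All early links between $y_{i-1}$ and $y_i$ lie in block $i$. So the credit of this part of the chain is at most $G_i(y_{i-1},y_i)$, and also at most $G(y_{i-1},y_i)+\rho$. The auxiliary path $y_0,\dots,y_B$ therefore shows that $\Theta\ge D(e)-5B\Delta_0$. Our answer is at least $D(e)-7B\Delta_0\ge D(e)-\Delta$.
\end{proof}

\begin{lemma}[Cost]\label{lem:cost}
Let $\alpha=3\log r$ and $\beta=g/8$. The $(\ell,Q)$-scheme has density at most $(2^{13}\ell^\beta/Q)^\alpha$ and runs in $L^{O(1)}$ time.
\end{lemma}
\begin{proof}
The density bound is clear if $Q\ge\ell^g$ or $Q\le2^{13}$. Otherwise, counting the copies made by amplification, the scheme uses
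\begin{itemize}
\item one $(\ell/2,Q)$-scheme,
\item at most $(j+1)(60rj+1)\le200rj^2$ schemes with parameters $(\ell,2^jQ)$, for each $j\ge1$, and
\item at most $2000r$ schemes with parameters $(\ell/2,Q/128)$.
\end{itemize}
A block lies in at most two frames, so it is selected with probability at most $2q$. By induction and $2^\alpha=r^3$, the ratio of the density to the claimed bound is at most
\[ 2^{-\alpha\beta}+200r\sum_{j\ge1}j^2r^{-3j}+2q\cdot2000r\cdot r^{21}. \]
The first term is at most $1-\beta/2=1-\Omega(1/r)$. The second is $O(r^{-2})$. So is the third, since $r=\Theta(\log B)$ and $q=\exp(-(\log B)^{1/25})$. The sum is below $1$ for large $B$.

Next, the recursion contains at most $(\ell^8/Q)^\alpha$ schemes, not counting those with $Q\ge\ell^g$. This bound is at least $2$ whenever $Q<\ell^g$, and the corresponding ratio in the induction is at most
\[ \tfrac12+r^{-24}+O(r^{-2})+2000r\cdot r^{-3}<1. \]
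Each scheme has $L^{O(1)}$ possible queries with $1\le\Delta<L$, and we store their answers. Since $N_k\le\ell^r$, a query takes $L^{O(1)}$ time apart from its recursive calls.
\end{proof}

\begin{proof}[Proof of \Cref{thm:layers}]
The graph has at most $L^{C+2}$ vertices, so every thickness is at most $L^{(C+2)/r}=L^{g/2}$. Let $Q$ be the largest power of two not exceeding $L^{g/4}$, and let $\Delta$ be the least power of two that is at least $L^{1-g/4}$. Then $(e,\Delta)$ is $Q$-easy for every segment $e$.

By \Cref{lem:cost} and $\alpha\ge2$, the $(L,Q)$-scheme samples $O(L^{1-g/4})$ layers in expectation. If its sample is more than $100$ times this bound, we read nothing and answer $0$. Each answer is still correct with probability at least $0.89$. The medians of $O(\log L)$ independent copies are then correct for all segments at once with probability at least $2/3$. This proves the theorem with $\delta=g/8$.
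\end{proof}

\section{Proof of \texorpdfstring{\Cref{lem:block}}{the Constant Accuracy Lemma}}
\label{sec:block}

We arrange the layers in a tree of intervals. Each interval produces a sequence of estimates whose allowed error shrinks by a fixed amount $\kappa$ per unit of time. To take a step, it predicts a good route from the older estimates of its children, and checks the prediction on a random half of them. On average, a child therefore needs to run for half a step less than its parent. Deep in the tree, almost no interval needs to run at all. Predictions can fail, but only at a few times. Shifting the children's clocks at random keeps their failures from coinciding.

Let $M$ be a large power of four, and set
\[ T=M^{24},\quad d=4T,\quad B=M^d/2,\quad \kappa=1/T,\quad \tau=\kappa/\sqrt M,\quad \tau'=\tau/M. \]
Let $W=B^{C'}$. Constants in $O(\cdot)$ may depend on $C'$ but not on $M$.

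Extend the graph to $M^d$ layers by adding dummy layers, which join each vertex to its own copy with weight zero. The number of dummy layers placed in front is a uniformly random \emph{offset} in $\{0,\dots,B-1\}$. Extend the given segment to a segment $e^*$ of length $M^d$. Also choose a uniformly random \emph{order} on the vertices of each slice.

The \emph{intervals of level $j$} are the ranges of slices $[hM^j,(h+1)M^j]$ inside $[0,M^d]$. For $j\ge1$, such an interval $I$ is divided into children $I_1,\dots,I_M$ by $M-1$ slices, which we call \emph{cuts of level $j$}. A segment $e$ \emph{spans} $I$ if its ends lie in the two end slices of $I$. We then write $\bar D(e)=D(e)/|I|$. A \emph{route} $p$ for $e$ is a chain whose links $e_1,\dots,e_M$ span the children.

Let $D_0$ denote heaviest path weights computed from the public numbers alone, so that $D_0(e)\le D(e)\le D_0(e)+|e|$. For $e=(u,v)$ spanning $I$ and a cut $x$ of $I$, let
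\[ \Gamma(e,x)=\{z\text{ in slice }x:\ D_0(u,z)+D_0(z,v)\ge D_0(e)-2|I|\}. \]
Give every vertex of slice $x$ mass $1/(2W)$, and give the $h$th vertex of $\Gamma(e,x)$ in the random order an additional mass $1/(4h^2)$. These masses sum to less than $1$. The \emph{prior} $\pi(p)$ of a route is the product of the masses of its $M-1$ inner vertices. Thus $\sum_p\pi(p)\le1$, and $\pi$ does not depend on the hidden numbers.

\paragraph*{Step 1: A nearly optimal path with large prior.}

\begin{lemma}[Reference Path]\label{lem:ref}
There is a path $P$ for $e^*$, depending on the offset and the order, of weight at least $D(e^*)-M^{d-1}$, whose routes $p_I$ in the intervals $I$ of positive level satisfy
\[ \E\sum_I\frac{|I|}{M^{d+1}}\ln\frac1{\pi(p_I)}=O(d\log M). \]
\end{lemma}
\begin{proof}
Fix an optimal path $P^*$. An \emph{$(x,s)$-detour} is a path for $e^*$ of weight at least $D(e^*)-s$ that agrees with $P^*$ in all slices at distance at least $s$ from $x$. Let $A(x,s)$ be the set of vertices of slice $x$ on such detours. This set is nonempty and grows with $s$.

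A cut $x$ of level $j$ has \emph{radius} $s_j=\lfloor M^{j-60}\rfloor$ and \emph{window} $[x-s_j,x+s_j]$. An interval of level $j$ is \emph{spoiled} if it meets the window of a cut of level $j'\ge j+59$. There are at most $M^{d-j'+1}$ cuts of level $j'$, and each spoils level-$j$ intervals of total length at most $4M^{j'-59}$. So at each level, at most a fraction $4dM^{-58}\le1/d$ of the intervals is spoiled.

Call the cuts of unspoiled intervals \emph{used}. Their windows are pairwise disjoint. To see this, take used cuts of levels $j\le j'$. If $j'\ge j+59$, the claim follows from the definition of spoiled. Otherwise both radii are at most $M^{j-2}$, while the cuts are at least $M^{j-1}$ apart.

To form $P$, at each used cut $x$ of level $j$ follow an $(x,s_j)$-detour through the first vertex of $A(x,s_j)$ in the random order. The total loss is at most $dM^{d-59}\le M^{d-1}$.

Let $I$ be an unspoiled interval of level $j$, let $e$ be the segment of $P$ spanning it, and let $x$ be one of its cuts. We claim that
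\begin{equation}\label{eq:sandwich}
A(x,s_j)\subseteq\Gamma(e,x)\subseteq A(x,M^{j+1}).
\end{equation}
Let $I^+$ be the union of $I$ with the used windows that meet it. These windows have radius at most $M^{j-2}$, so $|I^+|\le2|I|$, and their radii sum to at most $|I|$. At the ends of $I^+$ the paths $P$ and $P^*$ agree. So whichever detours are taken in these windows, the resulting path is within $|I|$ of optimal on $I^+$, and hence on $I$.

Changing the detour at $x$ does not change $e$. So every $z\in A(x,s_j)$ has $\slack_e(z)\le|I|$, which implies $z\in\Gamma(e,x)$. Conversely, every $z\in\Gamma(e,x)$ has $\slack_e(z)\le3|I|$. Reroute $P$ through $z$ inside $I$, and follow $P^*$ outside $I^+$. This is an $(x,4|I|)$-detour, which proves \eqref{eq:sandwich}.

In a random order of $a$ elements, the first of $b$ specified elements has expected position $(a+1)/(b+1)\le a/b$. Let $\mu_x$ be the mass of the vertex of $P$ at the used cut $x$. By \eqref{eq:sandwich} and Jensen's inequality, for every fixed offset
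\[ \E\ln(1/\mu_x)\le\ln4+2\ln\frac{|A(x,M^{j+1})|}{|A(x,s_j)|}. \]

In the sum to be bounded, a cut of level $j$ has coefficient $M^{j-1-d}$, and the coefficients at one level sum to at most $1$. Unused cuts therefore contribute at most $\ln(2W)$ in total, and the terms $\ln4$ contribute $O(d)$.

The ratio above is $1$ in a dummy slice. For each of the $B+1$ original slices, the sets $A(x,s)$ do not depend on the offset, and the slice is a cut of level $j$ with probability at most $M^{1-j}$. Since $M^{j+1}=s_{j+61}$, the logarithms of its ratios telescope over $j$ to at most $61\ln W$. So the ratios contribute at most $122\ln W$ in expectation. Finally, $\ln W=O(d\log M)$.
\end{proof}

\paragraph*{Step 2: The estimates.}
Each interval of positive level independently draws a uniform integer $a\in[-M^8,M^8]$ and uniform bits $b_1,\dots,b_M$. Its $i$th child has \emph{shift} $a_i=(2i-M-1)a$. Note that $\sum_ia_i=0$ and $|a_i|<M^9$. Put $T'=T-M^9$.

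For each segment $e$ spanning an interval $I$ and each integer $t\le T$, we define a number $U_t(e)$ by
\[ U_t(e)=\begin{cases}D_0(e)/|I|+1&\text{if }t\le0,\\ \min\{U_{t-1}(e)+\kappa,\ U^*_t(e)\}&\text{if }t>0.\end{cases} \]
If $I$ has level $0$ or $t\ge T'$, then $U_t^*(e)=\bar D(e)$. Otherwise, for routes $p=(e_1,\dots,e_M)$ and $0\le s<T'$, let
\[ Y_s(p)=\frac1M\sum_iU_{s+a_i}(e_i),\qquad Z_s(p)=\min_{0\le s'\le s}Y_{s'}(p),\qquad
\Phi_s=\tau'\ln\sum_p\pi(p)\exp\frac{Z_s(p)}{\tau'}. \]
The potential $\Phi_s$ is nonincreasing in $s$. The \emph{prediction} at time $t$ is the distribution
\[ \nu_t(p)=\pi(p)\exp\big((Z_{t-1}(p)-\Phi_{t-1})/\tau'\big). \]
Define the truncated increments
\[ \xi_{t,i}(p)=\max\{-\kappa,\ U_{t+a_i}(e_i)-U_{t-1+a_i}(e_i)\}\in[-\kappa,\kappa], \]
and their full and sampled sums
\[ Y'_t(p)=Y_{t-1}(p)+\frac1M\sum_i\xi_{t,i}(p),\qquad
\widehat Y_t(p)=Y_{t-1}(p)+\frac2M\sum_ib_i\,\xi_{t,i}(p). \]
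Then $U_t^*(e)$ is the number
\begin{equation}\label{eq:update}
\Phi_{t-1}+\max\Big\{-\kappa,\ \E_{p\sim\nu_t}\big[\widehat Y_t(p)-Z_{t-1}(p)\big]\Big\}-2\tau,
\end{equation}
approximated from below to within $\tau$ by a fixed rule, so that finite precision suffices.

Let $\zeta_t=\E_{p\sim\nu_t}[\widehat Y_t(p)-Y'_t(p)]$ be the sampling error. Neither $\nu_t$ nor the increments depend on the bits $b_i$ of $I$. So given all other randomness, $\zeta_t$ is a sum of $M$ independent signs with coefficients at most $\kappa/M$ in absolute value. Therefore
\begin{equation}\label{eq:noise}
\E\exp(\lambda\zeta_t)\le\exp(\lambda^2\tau^2/2)\qquad\text{for all real }\lambda.
\end{equation}

Our estimate of $D(e^*)$ is $M^dU_{t_0}(e^*)$ rounded to an integer, where $t_0=T-T/M$.

\paragraph*{Step 3: The layers that are read.}
Give the root interval time $t_0$. An interval with time $t\le0$ reads nothing. An interval with time $t>0$ reads all its layers if it has level $0$ or if $t\ge T'$. Otherwise it gives its $i$th child time $t+a_i-1+b_i$. By induction, the layers read inside an interval with time $t$ determine all its estimates up to time $t$. Let $S$ be the set of original layers that are read. It depends only on the offset, the shifts and the bits.

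On the way down to a fixed layer, the time performs a random walk. Its steps are independent, have mean $-1/2$, and lie in a range of length $2M^9$. The layer is read only if the walk reaches $T'$ or is positive after $d=4T$ steps. In either case the walk exceeds its mean by at least $M^{23}/2$ at some step. By Hoeffding's inequality this has probability at most $d\exp(-M^4/32)\le\exp(-M)$. Since $\log B\le M^{25}$, this is at most $q$.

\paragraph*{Step 4: The estimates are not too large.}
Let $\sigma_t=1-\kappa t$ be the error allowed at time $t$.

\begin{lemma}[Upper Tail]\label{lem:upper}
For every fixed offset and order, every segment $e$ spanning an interval, and every $t\le T$,
\[ \E\exp\big((U_t(e)-\sigma_t-\bar D(e))/\tau\big)\le1. \]
\end{lemma}
\begin{proof}
If $t\le0$, if $t\ge T'$, or if the level is $0$, the exponent is never positive. Otherwise we use induction on the level, and condition on $a$. Estimates in different children are then independent. The numbers $\sigma_{s+a_i}$ have average $\sigma_s$, and along any route the numbers $\bar D(e_i)$ have average at most $\bar D(e)$. Since $\tau'=\tau/M$, every route $p$ satisfies
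\[ \E\exp\frac{Y_{t-1}(p)-\sigma_{t-1}-\bar D(e)}{\tau'}\le1
\qquad\text{and}\qquad
\E\exp\frac{Y'_t(p)-\sigma_t-\bar D(e)}{\tau'}\le2^M. \]
For the second bound, note that $Y'_t(p)$ is the average of $\max\{U_{t+a_i}(e_i),U_{t-1+a_i}(e_i)-\kappa\}$. Since $\sigma_{s-1}=\sigma_s+\kappa$, each child contributes a factor of at most $2$.

Let $\Psi=\tau'\ln\sum_p\pi(p)\exp(Y'_t(p)/\tau')$. Sum the two bounds with weights $\pi(p)$, use $Z_{t-1}\le Y_{t-1}$, and take $M$th roots using Jensen's inequality. This gives
\[ \E\exp\frac{\Phi_{t-1}-\kappa-\sigma_t-\bar D(e)}{\tau}\le1
\qquad\text{and}\qquad
\E\exp\frac{\Psi-\sigma_t-\bar D(e)}{\tau}\le2. \]
By Jensen's inequality again,
\[ \Phi_{t-1}+\E_{\nu_t}[Y'_t-Z_{t-1}]\le\Phi_{t-1}+\tau'\ln\E_{\nu_t}\exp\frac{Y'_t-Z_{t-1}}{\tau'}=\Psi. \]
Thus $U_t(e)\le\max\{\Phi_{t-1}-\kappa,\ \Psi+\zeta_t\}-2\tau$. The number $\Psi$ does not depend on the bits $b_i$. So by \eqref{eq:noise}, the expectation in the lemma is at most $(1+2\exp(1/2))\exp(-2)<1$.
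\end{proof}

\paragraph*{Step 5: The estimates are not too small.}
Let $e_I$ be the segment of the reference path $P$ that spans $I$.

\begin{lemma}[Few Bad Times]\label{lem:lower}
For every interval $I$ there are a random number $V(I)\le\bar D(e_I)$ and a random set $\Bad(I)$ of at most $2M^2$ times such that
\[ U_t(e_I)\ge V(I)-\kappa\cdot\mathbf 1[t\in\Bad(I)]\qquad\text{for all }t\le T. \]
For the root interval, $\E[\bar D(e^*)-V(I)]=O(\log M/\sqrt M)$.
\end{lemma}
\begin{proof}
Both objects will depend only on the offset, the order, and the random choices of $I$ and its descendants. At level $0$, take $V(I)=\bar D(e_I)$ and $\Bad(I)=\emptyset$. At higher levels, let
\[ o(I)=\max_s\big|\{i:s+a_i\in\Bad(I_i)\}\big|,\qquad \zeta(I)=\max_{0<t<T'}|\zeta_t|, \]
where $\zeta_t$ refers to the segment $e_I$. Define
\[ V'=\frac1M\sum_iV(I_i)-\frac{\kappa\,o(I)}M-\tau'\ln\frac1{\pi(p_I)},\qquad
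V(I)=V'-\zeta(I)-4\tau. \]
Then $V(I)\le\bar D(e_I)$. Keeping only the term of $p_I$ in the potential shows that $\Phi_s\ge V'$ for all $0\le s<T'$.

For $0<t<T'$, let $x_t(p)=\max\{0,Z_{t-1}(p)-Y'_t(p)\}$. This lies in $[0,\kappa]$, because $Z_{t-1}\le Y_{t-1}\le Y'_t+\kappa$. Put $t$ in $\Bad(I)$ if
\[ \Phi_{t-1}<V'+\kappa\qquad\text{and}\qquad\E_{\nu_t}x_t>\tau. \]
From \eqref{eq:update} we have both
\[ U_t^*(e_I)\ge\Phi_{t-1}-\kappa-3\tau\qquad\text{and}\qquad
U_t^*(e_I)\ge\Phi_{t-1}-\E_{\nu_t}x_t-\zeta(I)-3\tau. \]
So $U_t^*(e_I)\ge V(I)-\kappa$ always, and $U_t^*(e_I)\ge V(I)$ unless $t$ is bad. Also $U_t(e_I)\ge V(I)$ for $t\le0$, and $U^*_t(e_I)\ge V(I)$ for $t\ge T'$. The claimed bound on $U_t(e_I)$ follows by induction on $t$.

Next we count the bad times. Since $Y_t\le Y'_t$, we have $Z_t\le Z_{t-1}-x_t$. By convexity, $\exp(-x/\tau')\le1-x/(2\kappa)$ for $x\in[0,\kappa]$. So at a bad time
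\[ \Phi_t-\Phi_{t-1}\le\tau'\ln\E_{\nu_t}\exp(-x_t/\tau')\le-\frac{\tau'\tau}{2\kappa}=-\frac{\kappa}{2M^2}. \]
The potential is below $V'+\kappa$ just before the first bad time, never increases, and never falls below $V'$. Hence there are at most $2M^2$ bad times.

It remains to bound the expected losses. The sets $\Bad(I_i)$ are independent of $a$. Children $i\ne i'$ are bad for a common $s$ only if $2(i-i')a$ is one of at most $4M^4$ differences of their bad times. A union bound over pairs shows that $o(I)\ge2$ with probability at most $M^{-2}$. Since $o(I)\le M$, we get $\E o(I)\le2$. By \eqref{eq:noise} and the standard bound on a maximum of subgaussian variables, $\E\zeta(I)\le\tau\sqrt{2\ln(2T)}$.

Now unroll the definition of $V$ from the root. Each interval $I$ appears with coefficient $|I|/M^d$, and the intervals of level $0$ contribute the weight of $P$ divided by $M^d$. By \Cref{lem:ref}, at the root
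\[ \E[\bar D(e^*)-V]\le\frac1M+d\left(\frac{2\kappa}M+\tau\sqrt{2\ln(2T)}+4\tau\right)+\tau\cdot O(d\log M). \]
This is $O(\log M/\sqrt M)$, since $d\kappa=4$ and $d\tau=4/\sqrt M$.
\end{proof}

\begin{proof}[Proof of \Cref{lem:block}]
Step 3 gives the required bound on $S$. We have $\sigma_{t_0}=1/M$. By \Cref{lem:upper} and Markov's inequality, with probability at least $0.995$
\[ U_{t_0}(e^*)\le\bar D(e^*)+1/M+\tau\ln200. \]
By \Cref{lem:lower} and Markov's inequality for the nonnegative variable $\bar D(e^*)-V$, with probability at least $0.995$
\[ U_{t_0}(e^*)\ge\bar D(e^*)-\kappa-O(\log M/\sqrt M). \]
So with probability at least $0.99$ our estimate has error $O(B\log M/\sqrt M)$, which is below $\gamma B$ for large $M$.
\end{proof}

\section{Open Problems}

\Cref{thm:lcs} improves the exponent of dynamic programming only by a tiny constant. We were not able to combine polynomial accuracy with a nearly linear running time. Is there, for every $\gamma>0$, a constant $c>0$ such that the LCS of two strings has a $1-n^{-c}$ approximation in $O(n^{1+\gamma})$ time? The natural first step is to decide whether \Cref{lem:block} holds with $B^{o(1)}$ sampled layers.

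It would also be interesting to know how small the error can be. What is the largest $c$ for which the LCS of two strings can be found with additive error $n^{1-c}$ in truly subquadratic time?

\end{document}
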